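# Diffusion limits for tree growth models with uniform backward dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** A tree growth chain with uniform backward dynamics defines a Markov chain on plane trees with $n$ leaves: delete a uniform leaf, then take a growth step. We prove that this down–up chain, started in stationarity and sped up by $n^2$, always converges to a reversible diffusion. Its relaxation time divided by $n^2$ converges to the inverse spectral gap of the diffusion. Nothing is assumed about the forward dynamics, and both results hold for all exchangeable combinatorial structures. If the contour function of the growth chain converges at a polynomial rate, then the contour function of the down–up chain converges as a process. This gives continuous excursion-valued Markov processes for a large class of fragmentation trees, including a lift of the Aldous diffusion to the Brownian excursion.

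## 1 Introduction

A growth procedure for random trees also gives a way of moving a tree of fixed size: one leaf is removed and another is grown. Our goal is to find the continuum limit of this motion for every growth procedure whose backward step is the removal of a uniform leaf.

Let $\mathbb T_n$ be the set of rooted plane trees with $n$ leaves in which the root has degree $1$ and no vertex has degree $2$, and let $\mathbb T=\bigcup_{n\ge1}\mathbb T_n$. We write $|\tau|$ for the number of leaves of $\tau$. For a set $A$ of leaves, $\tau|_A$ is the tree spanned by $A$ and the root, with vertices of degree $2$ suppressed. We write $\tau-v$ for the restriction to all leaves but $v$.

**Definition 1.1.** Following Geldbach [16], a *tree growth chain with uniform backward dynamics* is a Markov chain $(T_n,n\ge1)$ with $T_n\in\mathbb T_n$ such that, given $T_n$, the tree $T_{n-1}$ is distributed as $T_n-v$ for a uniform leaf $v$. For $n\geq 2$, its *down–up chain* $(Z^n_m,m\ge0)$ starts from the law of $T_n$ and moves as follows.

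1. Remove a uniform leaf from $Z^n_{m-1}$ and call the result $Y^n_m$.
2. Given $Y^n_m=\sigma$, sample $Z^n_m$ from $\mathbb P(T_n\in\cdot\mid T_{n-1}=\sigma)$.

This chain is stationary and reversible. We set $X^n_t=Z^n_{\lfloor n^2t\rfloor}$.

For Rémy's growth of uniform binary trees, this is the plane version of the Aldous chain [3]. Aldous conjectured in 1999 that his chain has a diffusion limit on continuum trees; see [14].

We first describe the state space. For $f:\mathbb T_k\to\mathbb R$, let $\hat f(\tau)$ be the average of $f(\tau|_A)$ over all sets $A$ of $k$ leaves, with $\hat f(\tau)=0$ if $|\tau|<k$. We call $\hat f$ a *pattern function*. Let $\overline{\mathbb T}$ be the compactification of $\mathbb T$ generated by the pattern functions, and let $\partial\mathbb T=\overline{\mathbb T}\setminus\mathbb T$.

Every growth chain converges almost surely to a point $T_\infty\in\partial\mathbb T$. The law $\nu$ of $T_\infty$ is the measure that decomposes the chain into extremal chains. Extremal chains were described by Evans, Grübel and Wakolbinger [10] for binary trees, and by Geldbach [16] in general, using Forman's interval partition trees [13] with a planar structure. Boundary points can therefore be thought of as plane continuum trees.

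**Definition 1.2.** For $f:\mathbb T_k\to\mathbb R$ and $\omega\in\partial\mathbb T$, set
$$\Gamma f(\omega)=\lim_{\tau\to\omega}\,|\tau|\sum_{v\text{ leaf of }\tau}\big(\hat f(\tau-v)-\hat f(\tau)\big)^2,\qquad Q(f)=\int\Gamma f\,d\nu .$$
The limit exists by Lemma 2.2. For $F\in L^2(\nu)$, set
$$\mathcal E(F)=\inf\Big\{\liminf_{j\to\infty}Q(f_j):\ \hat f_j\to F\text{ in }L^2(\nu)\Big\},\tag{1.1}$$
where the pattern size may depend on $j$.

If $\omega$ is represented by sampling from a measure, then $\Gamma$ is the carré du champ of a Fleming–Viot process acting on that measure. We can now state our main result.

**Theorem 1.3 (Diffusion limit).** *For every tree growth chain with uniform backward dynamics, $\mathcal E$ is a regular Dirichlet form on the support of $\nu$, and*
$$(X^n_t,t\ge0)\xrightarrow[n\to\infty]{d}(X_t,t\ge0)$$
*in the Skorokhod space $D([0,\infty),\overline{\mathbb T})$. The limit is the strong Markov process associated with $\mathcal E$, started from $\nu$. It is reversible and has continuous paths.*

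Let $t_{\rm rel}(n)$ be the inverse spectral gap of $Z^n$ on the support of the law of $T_n$. Let $\lambda=\inf\{\mathcal E(F):\operatorname{Var}_\nu F=1\}\in[0,\infty]$ be the spectral gap of $X$. On a one-point space the gap is infinite.

**Theorem 1.4 (Relaxation time).** *For every tree growth chain with uniform backward dynamics,*
$$t_{\rm rel}(n)\le\frac{n^2}{\lambda}+n\quad\text{for all }n\ge2,\qquad\text{and}\qquad\lim_{n\to\infty}\frac{t_{\rm rel}(n)}{n^2}=\frac1\lambda .$$

The only feature of trees used in these two theorems is that they can be restricted to sets of leaves. A *class with restrictions* assigns a finite set $S[A]$ of structures to each non-empty finite set $A$, and a map $S[B]\to S[A]$ to each injection $A\to B$, compatibly with identities and composition. Graphs, hypergraphs, permutations, set partitions, partial orders and non-plane trees are examples. The restrictions of an exchangeable random structure on $\mathbb N$ to $\{1,\dots,n\}$, taken up to isomorphism, form a growth chain with uniform backward dynamics.

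**Theorem 1.5 (Exchangeable structures).** *Theorems 1.3 and 1.4 hold for every class with restrictions, with $\mathbb T_n$ replaced by the set of isomorphism classes of structures on $n$ points.*

Diffusion limits of such chains go back to Borodin and Olshanski [6] and Petrov [26], who studied partitions. Löhr, Mytnik and Winter [19] found the limit of the Aldous chain in a space of algebraic trees, and Nussbaumer and Winter [25] treated Ford's model. The most general theorem we know is due to Féray and Rivera-Lopez [11]. They assume a commutation relation, namely that moving up and then down is a lazy version of moving down and then up. These works all rest on an exact computation of the generator.

The commutation relation is restrictive. It already fails for Rémy's chain on plane trees with four leaves, where moving up first gives extra weight to the moves that switch the side of a leaf. Theorem 1.3 needs no such relation.

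For the Aldous chain, the order $n^2$ of the relaxation time is due to Aldous [3] and Schweinsberg [27]. Féray and Teyssier [12] recently proved that the mixing time has the same order.

**Remark 1.6.** The infimum in (1.1) is needed. Suppose that $\nu$ consists of two atoms. By the sampling representation of [16] and Hoeffding's inequality, $T_n$ identifies $T_\infty$ with exponentially small error probability. The process $X$ is then constant in time and $\mathcal E=0$, although $Q$ need not vanish. Theorem 1.9 gives a large class of chains for which $\mathcal E(\hat f)=Q(f)$ and $\lambda>0$.

We now turn to graph distances, which the topology of $\overline{\mathbb T}$ does not control. The *contour function* $h_\tau\in C[0,1]$ of $\tau\in\mathbb T_n$ vanishes at $0$ and $1$ and is linear between consecutive multiples of $1/(2n)$. Its value at $(2i-1)/(2n)$ is the height of the $i$-th leaf from the left. Its value at $i/n$ is the height of the most recent common ancestor of leaves $i$ and $i+1$.

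For random variables $W_n\geq 0$, we write $W_n\lesssim n^{-\theta}$ if $\|W_n\|_p=O(n^{-\theta+\varepsilon})$ for all $p<\infty$ and $\varepsilon>0$. The next theorem turns a scaling limit for the growth chain into one for the down–up chain.

**Theorem 1.7 (Scaling limit).** *Suppose that there are $a_n>0$, $\delta>0$ and a random $H\in C[0,1]$ such that*
$$\|h_{T_n}/a_n-H\|_\infty\lesssim n^{-\delta}.\tag{1.2}$$
*Then $H=\eta(T_\infty)$ for a measurable map $\eta$, and*
$$\big((X^n_t,\,h_{X^n_t}/a_n),\,t\ge0\big)\xrightarrow[n\to\infty]{d}\big((X_t,H_t),\,t\ge0\big)$$
*in $D([0,\infty),\overline{\mathbb T}\times C[0,1])$, where $H_t=\eta(X_t)$ almost surely for each $t$. Moreover:*

1. *The map $t\mapsto H_t$ is locally Hölder continuous in the uniform norm, of every order less than $\delta$.*
2. *If $T_\infty$ is a measurable function of $H$, then $(H_t)$ is a reversible Markov process.*
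3. *The trees $X^n_t$, with edge lengths $1/a_n$ and the uniform measure on the leaves, converge as a process in the rooted Gromov–Hausdorff–Prokhorov topology to the real trees coded by $H_t$.*

We apply this to the sampling consistent Markov branching trees of Haas, Miermont, Pitman and Winkel [18], in the case without erosion or loss of mass.

**Construction 1.8.** Let $\kappa$ be a measure on the sequences $\mathbf s=(s_1\ge s_2\ge\dots\ge0)$ with $\sum_is_i=1$ and $s_1<1$, such that $0<\int(1-s_1)\,d\kappa<\infty$.

1. Let $(O(t),t\ge0)$ be the homogeneous interval fragmentation with dislocation measure $\kappa$, exchangeable order and no erosion [4, 5, 17]. This is a decreasing family of open subsets of $O(0)=(0,1)$, whose components are called *fragments*. Independently, each fragment $I$ is replaced at rate $\kappa(d\mathbf s)$ by intervals of lengths $s_i|I|$, placed in uniformly random order.
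2. For $u_1,\dots,u_n\in(0,1)$, let $T(u_1,\dots,u_n)$ be the tree whose non-root vertices are the distinct non-empty sets $\{j:u_j\in I\}$, where $I$ ranges over all fragments at all times. Ancestry is given by inclusion, and the planar order by the order of $(0,1)$. For almost all $u_1,\dots,u_n$ this tree lies in $\mathbb T_n$.
3. Set $T_n=T(U_1,\dots,U_n)$, where the $U_j$ are independent uniform variables, independent of $O$.

The backward dynamics are uniform because the $U_j$ are exchangeable. Multiplying $\kappa$ by a constant does not change the chain. We use two conditions on $\kappa$. In the second, $\mathbf s^{(i)}$ denotes the sequence $(s_j/(1-s_i),j\ne i)$.

**(R)** There are $c>0$, $\gamma\in(0,1)$ and $\delta\in(0,\gamma/2]$ such that $\kappa(s_1<1-\varepsilon)=c\varepsilon^{-\gamma}+O(\varepsilon^{\delta-\gamma})$ as $\varepsilon\downarrow0$.

**(D)** There are $a>0$, $\gamma<1$, $L\ge1$, a finite measure $K$ and a measurable function $w$ such that, for all measurable $\Psi\ge0$,
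$$\int\sum_is_i\Psi(s_i,\mathbf s^{(i)})\,\kappa(d\mathbf s)=\int K(d\mathbf r)\int_0^1\Psi(x,\mathbf r)\,w(x,\mathbf r)\,dx,$$
and $w_0(x)\le w(x,\mathbf r)\le Lw_0(x)$, where $w_0(x)=x^{a-1}(1-x)^{-1-\gamma}$.

If (D) holds with $L=1$ and $\gamma>0$, then (R) holds with $\delta=\gamma/2$. To see this, take $\Psi=x^{-1}\mathbf 1\{1/2<x<1-\varepsilon\}$.

**Theorem 1.9 (Markov branching trees).** *Let $(T_n)$ be given by Construction 1.8.*

1. *Under (R), condition (1.2) holds with $a_n=n^\gamma$, and $T_\infty$ is a function of $H$. The rescaled contour function of the down–up chain therefore converges to a continuous reversible Markov process $(H_t)$ in $C[0,1]$. The field $H_t(u)$ is locally Hölder continuous, of every order less than $\delta$ in $t$ and less than $\gamma$ in $u$.*
2. *Under (D), we have $\mathcal E(\hat f)=Q(f)$ for all $f$. If also $\gamma>-1$, then $\lambda\ge a(1+\gamma)/L$.*

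Here $H$ is the height function of the self-similar fragmentation tree of Haas and Miermont [17]. The convergence of leaf-height functions for a single tree goes back to [18]. We need a rate in all moments, which we prove in the appendix.

**Example 1.10 (Beta-splitting).** Aldous's beta-splitting model [2] is binary, with $\kappa(s_1\in dx)=x^\beta(1-x)^\beta dx$ on $(1/2,1)$ and $\beta>-2$. Condition (D) holds with $a=\beta+2$, $\gamma=-1-\beta$ and $L=1$. Hence $\lambda\ge|\beta|(\beta+2)$ for $\beta<0$, and Remark 5.5 covers $\beta\ge0$.

For every $\beta>-2$, the limit is thus an ergodic diffusion, and $t_{\rm rel}(n)/n^2$ has a positive finite limit. For $\beta<-1$ the contour functions converge as well.

**Example 1.11 (Rémy's chain).** The case $\beta=-3/2$ gives uniform plane binary trees, and $H$ is $2\sqrt2$ times a standard Brownian excursion [1, 18]. We obtain a continuous reversible Markov process on Brownian excursions with spectral gap at least $3/4$. It is Hölder continuous of all orders below $1/4$ in time and below $1/2$ in space.

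Forman, Pal, Rizzolo and Winkel [14] constructed the Aldous diffusion on non-plane real trees and proved convergence of the finite-dimensional distributions of the Aldous chain. By Theorem 1.7, the real tree coded by $H_t$ is their process, up to constant factors in space and time. So Aldous's conjecture holds at the level of excursions, with convergence on path space. Other dynamics for the Brownian excursion or tree, arising from different discrete moves, are studied in [30] and [9].

**Example 1.12 (Marchal's chain).** Let $\alpha\in(1,2)$, and let $\Delta$ be the ranked jumps on $[0,1]$ of a $1/\alpha$-stable subordinator, with sum $S$. Marchal's chain [21] with uniform planar order corresponds to $\kappa=\mathbb E[S;\Delta/S\in\cdot\,]$; see [18, 22]. By the Mecke formula, the left side of (D) is proportional to
$$\mathbb E\int_0^\infty y^{-1/\alpha}\,\Psi\Big(\frac y{y+S},\frac\Delta S\Big)\,dy .$$
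Substituting $x=y/(y+S)$ gives (D) with $a=\gamma=1-1/\alpha$ and $L=1$. We obtain a continuous reversible Markov process with a spectral gap whose stationary law is, up to a constant factor, that of the height function of the $\alpha$-stable tree. Sørensen [29] conjectured continuum-tree-valued limits for a family of down–up chains that includes the non-plane version of this one.

**Remark 1.13.** Our theorems concern reversible chains started in stationarity. The results of [11], where they apply, also cover arbitrary initial states and some non-reversible chains, and give the Feller property.

Our proofs use the forward dynamics only through reversibility. The finite-dimensional distributions are identified by Mosco convergence [23], and (1.1) is the regular part of $Q$ in the sense of Simon [28]. The key step is that averaging a function of $T_n$ given $T_\infty$ cannot increase its energy. Mollification plays a similar role for weighted Sobolev spaces [31].

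For tightness we split each move into its two halves. The down steps form a martingale, and the up steps form a martingale in reversed time. This is a variant of the decomposition of Lyons and Zheng [20]; see [24] for a discrete form.

Section 2 establishes the properties of pattern functions that we need. Section 3 proves Theorems 1.3–1.5, Section 4 proves Theorem 1.7, and Section 5 proves Theorem 1.9. The rate of convergence for Markov branching trees is deferred to Section 6.

## 2 Pattern functions

In this section we compare the energy $Q$ with the energy of the down–up chain. Concretely, $\overline{\mathbb T}$ is the closure of the image of the injective map $\tau\mapsto(\hat{\mathbf 1}_\sigma(\tau),\sigma\in\mathbb T)$ in $[0,1]^{\mathbb T}$. Since $\sum_{\sigma\in\mathbb T_k}\hat{\mathbf 1}_\sigma(\tau)=\mathbf 1\{|\tau|\ge k\}$, finite trees are isolated, and $\tau\to\omega\in\partial\mathbb T$ forces $|\tau|\to\infty$.

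For $m\ge k$, replacing $f:\mathbb T_k\to\mathbb R$ by the restriction of $\hat f$ to $\mathbb T_m$ does not change $\hat f$ on large trees. It therefore changes neither $\hat f|_{\partial\mathbb T}$ nor $\Gamma f$. In this way we can add functions with different pattern sizes, and $Q$ is a non-negative quadratic form. The first lemma is standard.

**Lemma 2.1.** *The pattern functions are dense in $C(\partial\mathbb T)$. Almost surely $T_n$ converges to some $T_\infty\in\partial\mathbb T$, which generates the tail $\sigma$-field of $(T_n)$ up to null sets. For $f:\mathbb T_k\to\mathbb R$ and $k\le n\le\infty$,*
$$\mathbb E[f(T_k)\mid T_n]=\hat f(T_n).\tag{2.1}$$

*Proof.* Up to an error $O(1/|\tau|)$, the product $\hat f(\tau)\hat g(\tau)$ is the average of $f(\tau|_A)g(\tau|_B)$ over disjoint sets $A,B$. This average is a pattern function. So the pattern functions form an algebra on $\partial\mathbb T$, and the Stone–Weierstrass theorem applies.

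The time reversal of $(T_n)$ is Markov. Hence, given $(T_m,m\ge n)$, the tree $T_k$ is distributed as the restriction of $T_n$ to a uniform set of $k$ leaves. Reverse martingale convergence now gives the limit $T_\infty$ and (2.1).

Finally, let $W$ be a function of $(T_1,\dots,T_k)$. Then $\mathbb E[W\mid T_m,m\ge k]=f(T_k)$ for some $f$, so the conditional expectation of $W$ given the tail $\sigma$-field is $\hat f(T_\infty)$. Such $W$ are dense in $L^2$, so every tail variable is a function of $T_\infty$. ∎

For a leaf $v$ of $\tau$, let $f_v(\tau)$ be the average of $f(\tau|_A)$ over the $k$-sets containing $v$. Define $f\odot f$ on $\mathbb T_{2k-1}$ as the average of $f(\tau|_A)f(\tau|_B)$ over the pairs of $k$-sets with $|A\cap B|=1$.

**Lemma 2.2.** *Let $f:\mathbb T_k\to\mathbb R$ and $\tau\in\mathbb T_n$ with $n\ge2k$. For every leaf $v$,*
$$\hat f(\tau-v)-\hat f(\tau)=-\frac k{n-k}\big(f_v(\tau)-\hat f(\tau)\big).\tag{2.2}$$
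*If $v$ is a uniform leaf and $A$ a uniform $k$-set, then (2.2) has mean zero and*
$$\operatorname{Var}f_v(\tau)\le\frac1k\operatorname{Var}f(\tau|_A).\tag{2.3}$$
*The expression in the definition of $\Gamma f$ is bounded in $\tau$, its limit exists, and*
$$\Gamma f(\omega)=k^2\lim_{\tau\to\omega}\operatorname{Var}f_v(\tau)=k^2\big(\widehat{f\odot f}(\omega)-\hat f(\omega)^2\big).\tag{2.4}$$

*Proof.* Splitting according to whether $v\in A$ gives $\hat f(\tau)=\frac knf_v(\tau)+\frac{n-k}n\hat f(\tau-v)$, which is (2.2). The mean of $f_v(\tau)$ is $\hat f(\tau)$.

Put $\varsigma^2=\operatorname{Var}f_v(\tau)$ and $W=\sum_{v\in A}(f_v(\tau)-\hat f(\tau))$. Then $\operatorname{Cov}(f(\tau|_A),W)=k\varsigma^2$ and $\operatorname{Var}W=k\frac{n-k}{n-1}\varsigma^2\le k\varsigma^2$. The Cauchy–Schwarz inequality gives (2.3).

Two independent uniform $k$-sets containing $v$ have another leaf in common with probability $O(1/n)$. The mean of $f_v(\tau)^2$ is therefore $\widehat{f\odot f}(\tau)+O(1/n)$. Together with (2.2), this proves the remaining claims. ∎

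For $f:\mathbb T_n\to\mathbb R$, the Dirichlet form of the sped-up down–up chain is
$$\mathcal E_n(f)=\frac{n^2}2\,\mathbb E\big[(f(Z^n_1)-f(Z^n_0))^2\big]=n^2\min_{g:\mathbb T_{n-1}\to\mathbb R}\mathbb E\big[(f(T_n)-g(T_{n-1}))^2\big].\tag{2.5}$$
The second equality holds because $Z^n_0$ and $Z^n_1$ are independent and identically distributed given $Y^n_1$. The next lemma is the main tool of the paper. In it, the pattern size equals the size of the trees on which the chain runs.

**Lemma 2.3.** *For all $n\ge2$ and $f:\mathbb T_n\to\mathbb R$,*
$$Q(f)\le\mathcal E_n(f)\qquad\text{and}\qquad\mathbb E\big[\operatorname{Var}(f(T_n)\mid T_\infty)\big]\le\frac1n\mathcal E_n(f).$$

*Proof.* Let $g$ attain the minimum in (2.5). For $\sigma\in\mathbb T_n$, let $r(\sigma)$ be the average of $(f(\sigma)-g(\sigma-v))^2$ over the leaves $v$. By (2.1),
$$n^2\int\hat r\,d\nu=n^2\,\mathbb E[r(T_n)]=\mathcal E_n(f).$$

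Let $\tau$ be a large tree and let $\zeta_1,\dots,\zeta_n$ be independent uniform leaves of $\tau$. Let $\phi$ be the value of $f$ on the restriction of $\tau$ to these leaves. Let $\phi_i$ be the value of $g$ on the restriction to $(\zeta_j,j\ne i)$. Set each of these variables to $0$ if the leaves involved are not distinct.

Since $\phi_1$ is independent of $\zeta_1$,
$$\operatorname{Var}\big(\mathbb E[\phi\mid\zeta_1]\big)=\operatorname{Var}\big(\mathbb E[\phi-\phi_1\mid\zeta_1]\big)\le\mathbb E[(\phi-\phi_1)^2].$$
Since $\phi_i$ does not involve $\zeta_i$, the Efron–Stein inequality gives
$$\operatorname{Var}\phi\le\sum_{i=1}^n\mathbb E[(\phi-\phi_i)^2]=n\,\mathbb E[(\phi-\phi_1)^2].$$

Now let $\tau\to\omega\in\partial\mathbb T$ with $n$ fixed. Repeated leaves have probability $O(1/|\tau|)$, also conditionally on $\zeta_1$. Thus $\mathbb E[\phi\mid\zeta_1=v]=f_v(\tau)+O(1/|\tau|)$ and $\mathbb E[(\phi-\phi_1)^2]\to\hat r(\omega)$. By (2.4), the two inequalities become
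$$\Gamma f(\omega)\le n^2\hat r(\omega),\qquad\widehat{f^2}(\omega)-\hat f(\omega)^2\le n\,\hat r(\omega).$$
Integrating against $\nu$ completes the proof. ∎

## 3 The diffusion limit

We work in the single Hilbert space $L^2$ of square-integrable functions of the whole chain $(T_n,n\ge1)$. For $n\le\infty$, let $P_n=\mathbb E[\,\cdot\mid T_n]$ and let $L^2_n$ be its range, so that $L^2_\infty=L^2(\nu)$. We regard $\mathcal E_n$ and $\mathcal E$ as functionals on $L^2$ that are infinite outside $L^2_n$ and $L^2_\infty$ respectively.

The transition operator of $Z^n$ is $K_n=P_nP_{n-1}P_n$. It satisfies $0\le K_n\le P_n$, and $\mathcal E_n$ is the form of $A_n=n^2(P_n-K_n)$ on $L^2_n$. We will deduce the theorems from two propositions.

**Proposition 3.1.** *The functional $\mathcal E$ is a closed, densely defined quadratic form on $L^2(\nu)$, and the pattern functions are a core. Let $A$ be the non-negative self-adjoint operator with $\mathcal E(F)=\|A^{1/2}F\|^2$.*

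1. *If $u_n\to u$ weakly in $L^2$, then $\mathcal E(u)\le\liminf\mathcal E_n(u_n)$. The same holds along subsequences.*
2. *For every $u\in L^2$ there is a sequence $u_n\to u$ in norm with $\limsup\mathcal E_n(u_n)\le\mathcal E(u)$.*
3. *If $m_n/n^2\to t>0$, then $K_n^{m_n}\to e^{-tA}P_\infty$ strongly.*

**Proposition 3.2.** *For each $p\ge2$ there is a constant $C_p$, depending only on $p$, such that for all $n\ge2k$, $m\ge1$ and $f:\mathbb T_k\to\mathbb R$,*
$$\|\hat f(Z^n_m)-\hat f(Z^n_0)\|_p\le C_p\,\frac{\sqrt{km}+km^{1/p}}n\,\|f(T_k)-\hat f(T_n)\|_p.$$

*Proof of Theorem 1.3.* Let $t_0<\dots<t_l$ and $F_0,\dots,F_l\in C(\overline{\mathbb T})$. For $n\le\infty$, let $M^n_j$ be multiplication by $F_j(T_n)$. By Lemma 2.1 and dominated convergence, $M_j^n\to M_j^\infty$ strongly. With $m_j=\lfloor n^2t_j\rfloor-\lfloor n^2t_{j-1}\rfloor$, Proposition 3.1 gives
$$\mathbb E\prod_{j=0}^lF_j(X^n_{t_j})=\big\langle1,M^n_0K_n^{m_1}M_1^n\cdots K_n^{m_l}M^n_l1\big\rangle\longrightarrow\big\langle1,M_0^\infty e^{-(t_1-t_0)A}M_1^\infty\cdots e^{-(t_l-t_{l-1})A}M_l^\infty1\big\rangle.\tag{3.1}$$

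For fixed $f$, Proposition 3.2 gives $\mathbb E|\hat f(Z^n_m)-\hat f(Z^n_0)|^4\le C(m/n^2)^2$. By Kolmogorov's criterion, the linear interpolations of the processes $\hat f(X^n)$ are tight. They differ from $\hat f(X^n)$ by $O(1/n)$, by (2.2). Applying this to the countably many coordinates of $\overline{\mathbb T}$ shows that $(X^n)$ is tight, with continuous limit points.

By (3.1), the limit $X$ is unique. It is a stationary reversible Markov process with semigroup $e^{-tA}$, and by continuity it stays in the support of $\nu$.

As a limit of Markov operators, $e^{-tA}$ preserves positivity and constants. So $\mathcal E$ is a Dirichlet form. It is regular because the pattern functions are both a core and uniformly dense. Every regular Dirichlet form has an associated Hunt process [15, Theorem 7.2.1]. Started from $\nu$, this process has the finite-dimensional distributions (3.1), and hence the law of $X$. ∎

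*Proof of Theorem 1.4.* Suppose that $\lambda>0$ and let $f:\mathbb T_n\to\mathbb R$. By (2.1), Lemma 2.3 and the bound $\mathcal E(\hat f)\le Q(f)$,
$$\operatorname{Var}f(T_n)=\operatorname{Var}_\nu\hat f+\mathbb E\big[\operatorname{Var}(f(T_n)\mid T_\infty)\big]\le\Big(\frac1\lambda+\frac1n\Big)\mathcal E_n(f).$$
This is the upper bound, which is trivial if $\lambda=0$.

Conversely, let $\operatorname{Var}_\nu F=1$ and $\mathcal E(F)<\infty$, and take $u_n\to F$ as in Proposition 3.1(2). Then $\operatorname{Var}u_n\to1$ and $t_{\rm rel}(n)/n^2\ge\operatorname{Var}(u_n)/\mathcal E_n(u_n)$. Hence $\liminf t_{\rm rel}(n)/n^2\ge1/\mathcal E(F)$, and it remains to optimise over $F$. ∎

*Proof of Theorem 1.5.* Sections 2 and 3 use only that each $\mathbb T_n$ is finite and that $(\tau|_B)|_A=\tau|_A$ for $A\subset B$. They apply unchanged with points in place of leaves. ∎

### 3.1 Convergence of the Dirichlet forms

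*Proof of Proposition 3.1.* By a diagonal argument, $\mathcal E$ is lower semicontinuous, and each $F\in L^2(\nu)$ has a *recovery sequence*: a sequence $(f_j)$ with $\hat f_j\to F$ and $Q(f_j)\to\mathcal E(F)$. Linear combinations of recovery sequences show that $\mathcal E$ is convex, is homogeneous of degree two, and satisfies
$$\mathcal E(F+G)+\mathcal E(F-G)\le2\mathcal E(F)+2\mathcal E(G).$$
Applying this to $F+G$ and $F-G$ gives the reverse inequality. So $\mathcal E$ is a closed quadratic form. It is densely defined because $\mathcal E(\hat f)\le Q(f)<\infty$.

If $\mathcal E(F)<\infty$ and $(f_j)$ is a recovery sequence, then
$$\mathcal E(\hat f_j-F)\le2Q(f_j)+2\mathcal E(F)-\mathcal E(\hat f_j+F).$$
By lower semicontinuity, the upper limit of the right side is at most $0$. So the pattern functions are a core.

(1) We may assume that $u_n=f_n(T_n)$. For each $N$, the weak limit $u$ is measurable with respect to $(T_m,m\ge N)$. Hence $u\in L^2_\infty$ by Lemma 2.1. It follows that $\hat f_n(T_\infty)=P_\infty u_n$ converges weakly to $u$. A convex lower semicontinuous functional is weakly lower semicontinuous, so Lemma 2.3 gives
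$$\mathcal E(u)\le\liminf\mathcal E(\hat f_n)\le\liminf Q(f_n)\le\liminf\mathcal E_n(u_n).$$

(2) Fix $f:\mathbb T_k\to\mathbb R$ and put $u_n=\hat f(T_n)$. Then $u_n\to\hat f(T_\infty)$ in $L^2$. Choosing $g=\hat f$ in (2.5), and using Lemma 2.2 and bounded convergence, we get
$$\mathcal E_n(u_n)\le n^2\,\mathbb E\big[(\hat f(T_{n-1})-\hat f(T_n))^2\big]\longrightarrow Q(f).$$
For general $u$ with $\mathcal E(u)<\infty$, take a recovery sequence $(f_j)$ and set $u_n=\hat f_{j(n)}(T_n)$, where $j(n)\to\infty$ slowly enough. If $\mathcal E(u)=\infty$, take $u_n=u$.

(3) This is Mosco's argument [23]. Put $R_n=(1+A_n)^{-1}P_n$ and $R=(1+A)^{-1}P_\infty$. For $v\in L^2$, the vector $R_nv$ is the unique minimiser of $J_n(u)=\mathcal E_n(u)+\|u-v\|^2$. Likewise, $Rv$ is the unique minimiser of $J(u)=\mathcal E(u)+\|u-v\|^2$.

Let $u$ be the weak limit of a subsequence of the bounded sequence $(R_nv)$. Along this subsequence, (1) and (2) give
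$$J(u)\le\liminf J_n(R_nv)\le\limsup J_n(R_nv)\le J(Rv).$$
So $u=Rv$ and equality holds throughout. Each of the two terms of $J_n$ satisfies the lower bound separately, so $\|R_nv-v\|\to\|Rv-v\|$. Together with weak convergence, this shows that $R_n\to R$ strongly.

These operators are self-adjoint with spectrum in $[0,1]$. By polynomial approximation, $\chi(R_n)\to\chi(R)$ strongly for all $\chi\in C[0,1]$. The choice $\chi(x)=e^{-t(1/x-1)}$, $\chi(0)=0$, gives $e^{-tA_n}P_n\to e^{-tA}P_\infty$. Finally,
$$\|K_n^{m_n}-e^{-tA_n}P_n\|\le\sup_{0\le x\le1}\big|x^{m_n}-e^{-tn^2(1-x)}\big|\longrightarrow0.\qquad∎$$

### 3.2 A forward–backward estimate

*Proof of Proposition 3.2.* We drop the superscript $n$. Both half-steps of the chain are conditional distributions for the joint law of $(T_{n-1},T_n)$. Hence $(Z_0,Y_1,Z_1,\dots,Y_m,Z_m)$ has the same law as its reversal. In the identity
$$\hat f(Z_m)-\hat f(Z_0)=\sum_{j=1}^m\big(\hat f(Y_j)-\hat f(Z_{j-1})\big)-\sum_{j=1}^m\big(\hat f(Y_j)-\hat f(Z_j)\big),$$
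the two sums therefore have the same law. It suffices to bound the first.

Let $D_j=\hat f(Y_j)-\hat f(Z_{j-1})$, and let $\mathcal G_j$ be the history up to $Z_j$. By Lemma 2.2, the $D_j$ are martingale differences for $(\mathcal G_j)$. Put $e=\|f(T_k)-\hat f(T_n)\|_p$.

The quantity $f_v(\tau)$ is the conditional expectation of $f(\tau|_A)$ given a uniform element $v$ of the uniform $k$-set $A$. So (2.2) and Jensen's inequality give $\|D_j\|_p\le2ke/n$. By (2.2) and (2.3),
$$\big\|\mathbb E[D_j^2\mid\mathcal G_{j-1}]\big\|_{p/2}\le\frac{4k}{n^2}\big\|\operatorname{Var}(f(T_k)\mid T_n)\big\|_{p/2}\le\frac{4k}{n^2}e^2.$$
The claim now follows from the Burkholder–Rosenthal inequality [8],
$$\Big\|\sum_jD_j\Big\|_p\le C_p\Big\|\sum_j\mathbb E[D_j^2\mid\mathcal G_{j-1}]\Big\|_{p/2}^{1/2}+C_p\Big(\sum_j\|D_j\|_p^p\Big)^{1/p}.\qquad∎$$

## 4 Scaling limits

To control the contour function over a time $t$, we approximate it by a pattern function of size $k\approx1/t$. By Proposition 3.2, the approximation moves during this time by little more than the approximation error.

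*Proof of Theorem 1.7.* Put $g_n(\tau)=h_\tau/a_n$ for $\tau\in\mathbb T_n$. By (1.2) and the Borel–Cantelli lemma, $g_n(T_n)\to H$ almost surely. So $H$ is tail measurable, and $H=\eta(T_\infty)$ by Lemma 2.1. Set $g_\infty=\eta$. We write $\|\cdot\|_{p,\infty}$ for the $L^p$ norm of the uniform norm.

**Step 1: approximation.** Averaging pointwise defines a continuous map $\hat g_k:\overline{\mathbb T}\to C[0,1]$. Fix $0<\theta<\delta$ and $p\ge2$. For $k\le n\le\infty$, condition (1.2) gives $\|g_n(T_n)-g_k(T_k)\|_{p,\infty}\le Ck^{-\theta}$. Conditioning on $T_n$ and using (2.1), we get
$$\|g_n(T_n)-\hat g_k(T_n)\|_{p,\infty}\le Ck^{-\theta},\qquad\|g_k(T_k)-\hat g_k(T_n)\|_{p,\infty}\le2Ck^{-\theta}.\tag{4.1}$$

**Step 2: increments.** For $1\le m\le n^2$, choose $k=\lfloor\min(n^2/m,n/2)\rfloor$. Then $\sqrt{km}/n\le1$ and
$$km^{1/p}/n\le k^{1/p}(k/n)^{1-2/p}\le k^{1/p}.$$
The values of $\hat g_k$ are linear between the $2k+1$ points $u=j/(2k)$. Apply Proposition 3.2 to $f=g_k(\cdot)(u)$ at each of these points, and sum the $p$-th powers. With (4.1), this yields
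$$\|g_n(Z^n_m)-g_n(Z^n_0)\|_{p,\infty}\le Ck^{-\theta}+C(2k+1)^{1/p}k^{1/p}k^{-\theta}.$$
We may take $p$ arbitrarily large and $\theta$ arbitrarily close to $\delta$. Hence, for all $\theta<\delta$ and $p<\infty$,
$$\|g_n(Z^n_m)-g_n(Z^n_0)\|_{p,\infty}\le C\max(m/n^2,1/n)^\theta,\qquad1\le m\le n^2.\tag{4.2}$$

**Step 3: convergence.** The right side of (4.2) is at most $C(m/n^2)^{\theta/2}$, and the laws of $g_n(T_n)$ are tight in $C[0,1]$. By Kolmogorov's criterion, the linear interpolations in time of the processes $g_n(X^n)$ are tight in $C([0,\infty),C[0,1])$. By (4.2) with $m=1$, the probability of a jump larger than $\varepsilon$ in a bounded time interval is $O(n^{2-\theta p})$. This tends to $0$ for large $p$. So the pairs $(X^n,g_n(X^n))$ are tight, with continuous limit points.

For fixed $k$, Theorem 1.3 shows that $(X^n,\hat g_k(X^n))$ converges to $(X,\hat g_k(X))$. By stationarity and (4.1), at each fixed time the error made in replacing $g_n$ by $\hat g_k$ tends to $0$ as $k\to\infty$, uniformly in $k\le n\le\infty$. The limiting finite-dimensional distributions are therefore those of $(X_t,\eta(X_t))$.

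**Step 4: the remaining claims.** By (4.2) and Fatou's lemma,
$$\|H_t-H_{t'}\|_{p,\infty}\le C|t-t'|^\theta\qquad\text{for }|t-t'|\le1,\tag{4.3}$$
which gives claim 1. If $T_\infty$ is a function of $H$, then $H_t$ and $X_t$ generate the same $\sigma$-field up to null sets. This gives claim 2.

For claim 3, consider the real trees coded by two functions $h$ and $h'$, each carrying the image of Lebesgue measure. Pairing points with the same parameter couples the two measures and has distortion at most $4\|h-h'\|_\infty$. So the coding map is continuous for the Gromov–Hausdorff–Prokhorov topology.

The function $g_n(\tau)$ codes $\tau$ with edge lengths $1/a_n$. Moving the mass of $[(i-1)/n,i/n]$ to the $i$-th leaf displaces it by at most the modulus of continuity of $g_n(\tau)$ at scale $1/n$. By Step 3, this tends to $0$ in probability for $\tau=X^n_t$, locally uniformly in $t$. ∎

## 5 Markov branching trees

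From now on, $(T_n)$ is given by Construction 1.8 and $t$ denotes the time of the fragmentation. Let $I_u(t)$ be the fragment containing $u$ at time $t$, with $I_u(t)=\emptyset$ if $u\notin O(t)$.

We use the following consequences of the Poissonian construction [4, 5, 17]. Fragments change only through countably many *splits*, which occur at distinct times. The branching property holds at fixed times and at the stopping times that enumerate the splits. For an independent uniform $U$, the process $-\log|I_U(t)|$ is a subordinator without drift or killing, with Laplace exponent
$$\Phi(q)=\int\Big(1-\sum_is_i^{q+1}\Big)\kappa(d\mathbf s).$$
In particular, the length $\ell(t)$ of the longest fragment satisfies
$$\mathbb E[\ell(t)^2]\le\mathbb E|I_U(t)|=e^{-t\Phi(1)}.\tag{5.1}$$
Finally, a block of $j$ sample points lying in one fragment is divided at rate $\Phi(j-1)$.

**Proposition 5.1.** *Under (R), condition (1.2) holds with $a_n=n^\gamma$. For every $\theta<\gamma$, the $\theta$-Hölder norm of $H$ has finite moments of all orders. Furthermore, $T_\infty$ is a measurable function of $H$.*

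**Proposition 5.2.** *Under (D), we have $\mathcal E(\hat f)=Q(f)$ for all $f$.*

**Proposition 5.3.** *Under (D) with $\gamma>-1$, we have $a(1+\gamma)\operatorname{Var}_\nu\hat f\le L\,Q(f)$ for all $f$.*

*Proof of Theorem 1.9.* Part 1 follows from Proposition 5.1 and Theorem 1.7. For the joint Hölder continuity, combine (4.3) with the moments of the Hölder norm of $H$, and apply Kolmogorov's criterion in two parameters. Part 2 follows from Propositions 5.2 and 5.3, because the inequality in the latter passes to $\mathcal E$ along recovery sequences. ∎

### 5.1 Derivatives at a split

We differentiate with respect to the proportions of a single split, in the spirit of the Malliavin calculus for Poisson measures [7]. Fix $f:\mathbb T_k\to\mathbb R$. The law of large numbers for $U$-statistics gives
$$F:=\hat f(T_\infty)=\int f(T(u_1,\dots,u_k))\,du_1\cdots du_k.$$
Define the random function
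$$\nabla f(u)=k\Big(\int f(T(u,u_2,\dots,u_k))\,du_2\cdots du_k-F\Big).$$
Applying the same law of large numbers to $f\odot f$ in (2.4), we find $Q(f)=\mathbb E\|\nabla f\|^2$. In this section, norms and inner products are those of $L^2(0,1)$.

A *marked split* $(b,i)$ consists of a split $b$ of a fragment $I$, together with one of the resulting pieces $I_i$, of length $s_i|I|$. Put
$$\psi_{b,i}=\frac{\mathbf 1_{I_i}}{s_i}-\frac{\mathbf 1_{I\setminus I_i}}{1-s_i}.$$

**Lemma 5.4.** *Almost surely, the functions $\psi_{b,i}$ and the constants span a dense subspace of $L^2(0,1)$. Moreover, every $G\in L^2(0,1)$ satisfies*
$$\sum_{(b,i)}s_i\cdot s_i(1-s_i)\langle G,\psi_{b,i}\rangle^2\le\|G\|^2.\tag{5.2}$$

*Proof.* Let $\Pi_b$ be the projection onto the functions that vanish outside $I$, have mean zero and are constant on each piece of $b$. For two different splits, either the two fragments are disjoint or one lies in a piece of the other. So the ranges of the $\Pi_b$ are orthogonal.

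The function $\psi_{b,i}$ lies in the range of $\Pi_b$ and has squared norm $|I|/(s_i(1-s_i))$. Hence $s_i(1-s_i)\langle G,\psi_{b,i}\rangle^2\le\|\Pi_bG\|^2$. Summing with the weights $s_i$ gives (5.2).

Let $J$ be a fragment at an integer time. At each split $(b,i)$ along its ancestral line, consider $\mathbf 1_{I_i}/|I_i|-\mathbf 1_I/|I|$, which is a multiple of $\psi_{b,i}$. These functions are orthogonal. For each of them, both the squared norm and the inner product with $\mathbf 1_J/|J|-1$ equal $1/|I_i|-1/|I|$.

The length of the ancestor of $J$ changes only by jumps, so these numbers add up to $1/|J|-1=\|\mathbf 1_J/|J|-1\|^2$. Bessel's inequality is thus an equality, and $\mathbf 1_J$ lies in the closed span. Such indicators span a dense subspace, since $O(t)$ has full measure and $\ell(t)\to0$. ∎

We describe a fragmentation with a marked split by two coordinates. The first is $x=s_i$. The second, $z$, records everything else:

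- the time of $b$, the history before that time, and the fragment $I$;
- the later evolution outside $I$;
- the sequence $\mathbf r=\mathbf s^{(i)}$ and the left-to-right order of all pieces;
- the later evolution inside each piece, rescaled to unit length.

The pair $(x,z)$ determines the fragmentation and the marked split. Under (D), the compensation formula and the branching property give
$$\mathbb E\sum_{(b,i)}s_i\,\Psi(x,z)=\int\Lambda(dz)\int_0^1\Psi(x,z)\,w(x,\mathbf r)\,dx\tag{5.3}$$
for all measurable $\Psi\ge0$. Under the $\sigma$-finite measure $\Lambda$, the time has Lebesgue measure, the past has its usual law, $I$ is summed over the current fragments, and $\mathbf r$ has measure $K$. The order is uniform, and the later evolutions are independent copies of $O$.

For $y\in[0,1]$, let $\mu_y$ be the probability measure with density $1+(y-s_i)\psi_{b,i}$. It keeps the mass of $I$ unchanged and gives the proportion $y$ of it to $I_i$. The polynomial
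$$F_z(y)=\int f(T(u_1,\dots,u_k))\,\mu_y(du_1)\cdots\mu_y(du_k)$$
depends only on $z$, because the genealogy is unchanged when the pieces are rescaled. We have
$$F_z(x)=F,\qquad F_z'(x)=\langle\nabla f,\psi_{b,i}\rangle.\tag{5.4}$$

### 5.2 Identification of the Dirichlet form

*Proof of Proposition 5.2.* Suppose that $\hat f_j\to0$ in $L^2(\nu)$ and $\nabla f_j\to G$ in $L^2(\mathbb P\otimes du)$. We show that $G=0$.

Passing to a subsequence, we may assume that $\hat f_j(T_\infty)\to0$ almost surely and that $\sum_j\mathbb E\|\nabla f_j-G\|^2<\infty$. Let $F_{j,z}$ be the polynomials associated with $f_j$, and write $\widetilde G(x,z)=\langle G,\psi_{b,i}\rangle$. By (5.2)–(5.4),
$$\sum_j\int\Lambda(dz)\int_0^1x(1-x)\big(F_{j,z}'(x)-\widetilde G(x,z)\big)^2w(x,\mathbf r)\,dx<\infty.$$
Since $w\ge w_0$, for $\Lambda$-almost every $z$ we have $F'_{j,z}\to\widetilde G(\cdot,z)$ in $L^2$ of each compact subinterval of $(0,1)$.

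Applying (5.3) to a null event shows that also $F_{j,z}(x)\to0$ for almost every $(x,z)$. So $\widetilde G(\cdot,z)$ has zero integral over almost every subinterval, and $\widetilde G=0$ almost everywhere. By (5.3) again, $G$ is almost surely orthogonal to every $\psi_{b,i}$. It is also orthogonal to the constants, since each $\nabla f_j$ is. Lemma 5.4 gives $G=0$.

Thus $\hat f\mapsto\nabla f$ is a well-defined closable operator. Now let $\hat f_j\to\hat f$ with $\liminf Q(f_j)<\infty$. Along a subsequence realising the lower limit, $\nabla f_j$ converges weakly. The limit is $\nabla f$, because the closure of the graph is weakly closed. Hence $Q(f)\le\liminf Q(f_j)$, which proves the claim. ∎

For binary $\kappa$, each $\Pi_b$ has rank one, and we obtain
$$\mathcal E(\hat f)=\mathbb E\sum_b\frac{s_1s_2}{|I|}\,\langle\nabla f,\psi_{b,1}\rangle^2.$$
By (5.4), this is a sum of Wright–Fisher energies, one for each branch point, with speed inversely proportional to the mass above that point.

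### 5.3 The spectral gap

*Proof of Proposition 5.3.* **Step 1: a Hardy inequality.** For a polynomial $g$ with $g(1)=0$, we claim that
$$a(1+\gamma)\int_0^1g^2w_0\,dx\le\int_0^1x(1-x)(g')^2w_0\,dx.\tag{5.5}$$
Expand the square in
$$0\le\int_0^1x^a(1-x)^{-\gamma}\Big(g'+\frac{(1+\gamma)g}{1-x}\Big)^2dx .$$
The cross term is $(1+\gamma)\int x^a(1-x)^{-1-\gamma}(g^2)'\,dx$. Integration by parts produces no boundary terms, since $a>0$ and $\gamma<1$. It turns the cross term into
$$-a(1+\gamma)\int g^2w_0\,dx-(1+\gamma)^2\int x^a(1-x)^{-2-\gamma}g^2\,dx .$$
The last term cancels the remaining term of the square, and (5.5) follows.

**Step 2: a martingale decomposition.** Let $(\mathcal F_t)$ be the filtration of $O$. For $\mathbf u\in(0,1)^k$, follow the genealogy of $\mathbf u$ up to time $t$, and complete each remaining block of $j$ points with an independent copy of $T_j$. Let $\varphi_t(\mathbf u)$ be the mean of $f$ over these completions. By the branching property,
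$$M_t:=\mathbb E[F\mid\mathcal F_t]=\int\varphi_t(\mathbf u)\,d\mathbf u.$$
For almost every $\mathbf u$, the map $t\mapsto\varphi_t(\mathbf u)$ is a step function with at most $k-1$ jumps, all at split times. So $M$ is a bounded martingale of bounded variation, and
$$\operatorname{Var}F=\mathbb E\sum_b(\Delta_bM)^2,$$
where $\Delta_bM$ is the jump at the time of $b$.

Let $(b,i)$ be a marked split at time $t$. The density of $\mu_1$ is constant on each fragment of $O(t)$, so the branching property also gives
$$\mathbb E[F_z(1)\mid\mathcal F_t]=\int\varphi_t\,d\mu_1^{\otimes k}.$$
Under $\mu_1$, all points of $I$ fall in $I_i$. The split then separates no points, and we may replace $\varphi_t$ by $\varphi_{t-}$. The value $\varphi_{t-}(\mathbf u)$ depends only on which fragments contain the coordinates of $\mathbf u$ just before the split. These fragments have the same mass under $\mu_1$ as under Lebesgue measure. The last integral therefore equals $M_{t-}$.

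Hence $\Delta_bM=\mathbb E[F_z(x)-F_z(1)\mid\mathcal F_t]$ for every piece $i$. Applying Jensen's inequality and averaging over $i$ with the weights $s_i$, we obtain
$$\operatorname{Var}F\le\mathbb E\sum_{(b,i)}s_i\big(F_z(x)-F_z(1)\big)^2.$$

**Step 3: conclusion.** Rewrite the right side using (5.3), and apply (5.5) to $g=F_z-F_z(1)$. Since $w_0\le w\le Lw_0$,
$$\frac{a(1+\gamma)}L\operatorname{Var}F\le\int\Lambda(dz)\int_0^1x(1-x)F_z'(x)^2\,w(x,\mathbf r)\,dx.$$
By (5.2)–(5.4), the right side is at most $\mathbb E\|\nabla f\|^2=Q(f)$. ∎

**Remark 5.5.** For beta-splitting with $\beta>-1$, the measure $\kappa$ is finite. Then $F$ is a function of independent $\mathrm{Beta}(\beta+1,\beta+1)$ proportions indexed by the infinite binary tree. Expansion in Jacobi polynomials shows that $(2\beta+2)\operatorname{Var}g(B)\le\mathbb E[B(1-B)g'(B)^2]$ for such a proportion $B$. Combining this with the Efron–Stein inequality, (5.4) and (5.2) gives $\lambda\ge2\beta+2$.

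## 6 Appendix: proof of Proposition 5.1

We first estimate the heights of the leaves, then the oscillation of $H$ between sample points, and finally combine the two. Throughout, we use that bounds of the form $\lesssim$ can be multiplied, and that they are preserved by maxima of polynomially many variables with uniform moment bounds.

The terms with $i\ge2$ contribute $O(1)$ to $\Phi$, so
$$\Phi(q)=(q+1)\int_0^1(1-\varepsilon)^q\,\kappa(s_1<1-\varepsilon)\,d\varepsilon+O(1).$$
By (R), after multiplying $\kappa$ by a constant we may assume that
$$|\Phi(j)-j^\gamma|\le Cj^{\gamma-\delta}\qquad\text{for all integers }j\ge0.\tag{6.1}$$
Define
$$H(u)=\int_0^\infty|I_u(t)|^\gamma\,dt,\qquad u\in[0,1].$$
By (5.1) and Minkowski's inequality, $\int_0^\infty\ell(t)^\varepsilon dt$ has all moments for every $\varepsilon>0$. In particular, so does $\sup H$.

### 6.1 Heights of leaves

Let $D$ be the height in $T_n$ of the leaf corresponding to $U_1$. We claim that
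$$\|D-n^\gamma H(U_1)\|_p\le Cn^{\gamma-\delta}\qquad\text{for all }p<\infty.\tag{6.2}$$
Let $y_t=|I_{U_1}(t)|$, and let $N_t$ be the number of points among $U_2,\dots,U_n$ that lie in $I_{U_1}(t)$. Given $y_t$, the variable $N_t$ is binomial with parameters $n-1$ and $y_t$. For $q\ge2$ we therefore have
$$\mathbb E[N_t^q\mid y_t]\le n^qy_t,\qquad\mathbb E\big[|N_t-ny_t|^q\mid y_t\big]\le Cn^{q/2}y_t,$$
where the second bound follows from the Marcinkiewicz–Zygmund inequality.

By (6.1), $|\Phi(N_t)-(ny_t)^\gamma|\le CN_t^{\gamma-\delta}+|N_t-ny_t|^\gamma$. Since $\delta\le\gamma/2$, for $p\ge4/\gamma$ we get
$$\|\Phi(N_t)-(ny_t)^\gamma\|_p\le Cn^{\gamma-\delta}e^{-t\Phi(1)/p}.$$
Hence $W=\int_0^\infty\Phi(N_t)\,dt$ satisfies $\|W-n^\gamma H(U_1)\|_p\le Cn^{\gamma-\delta}$. In particular, $\|W\|_p\le Cn^\gamma$.

The process $N$ is a Markov chain that leaves state $j$ at rate $\Phi(j)$, and it makes exactly $D-1$ jumps. Given $D$, the variable $W$ is thus a sum of $D-1$ independent standard exponential variables. It follows that $\|D-1\|_p\le\|W\|_p$, and then that
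$$\|W-(D-1)\|_p\le C\|D\|_p^{1/2}\le Cn^{\gamma/2}.$$
This proves (6.2).

### 6.2 Oscillation between sample points

Let $U_{(1)}<\dots<U_{(n)}$ be the ordered sample, with $U_{(0)}=0$ and $U_{(n+1)}=1$. We use three random variables.

1. Let $G_n$ be the largest gap $U_{(i+1)}-U_{(i)}$. Then $G_n\lesssim n^{-1}$.
2. For each vertex of $T_n$ given by a block of $j\ge2$ sample points, multiply the lifetime of the block by $\Phi(j-1)$. Let $V_n$ be the largest of these products. Along each ancestral line they are standard exponential variables, so $V_n\lesssim1$.
3. Let $B_n$ be the largest absolute increment of $h_{T_n}$ between consecutive multiples of $1/(2n)$. If $B_n>l$, then some leaf and its $l-1$ nearest ancestors are all rightmost children of branch points, or all leftmost children. Given the non-plane tree, the orders at the branch points are independent and uniform. Hence $\mathbb P(B_n>l)\le2n2^{-l}$, and $B_n\lesssim1$.

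A fragment containing $j$ sample points has length at most $(j+1)G_n$. For $j\ge2$ we have $(j+1)^\gamma\le C\Phi(j-1)$. So the integral of $|I|^\gamma$ over the lifetime of such a block is at most $CG_n^\gamma V_n$. A fragment with at most one sample point has length at most $\min(2G_n,\ell(t))$.

Fix a gap $[U_{(i)},U_{(i+1)}]$. Let $\rho$ be the time at which its endpoints are separated, with $\rho=0$ for $i\in\{0,n\}$. Before time $\rho$, the fragment $I_u(t)$ is the same for all $u$ in the gap. Afterwards, it either contains an endpoint of the gap or contains no sample point. Each endpoint passes through at most $B_n$ blocks after time $\rho$. Hence, for $0<\varepsilon<\gamma$, the oscillation of $H$ on every gap is at most
$$CB_nV_nG_n^\gamma+3(2G_n)^{\gamma-\varepsilon}\int_0^\infty\ell(t)^\varepsilon\,dt.$$
By a binomial tail bound, the largest number of gaps that meet an interval of length $1/n$ is $\lesssim1$. We conclude that
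$$\sup_{|u-u'|\le1/n}|H(u)-H(u')|\lesssim n^{-\gamma}.$$
Summing over dyadic $n$ shows that $H$ is continuous and that its $\theta$-Hölder norm has all moments for every $\theta<\gamma$.

### 6.3 Conclusion

Let $u\in[(i-1)/n,i/n]$, and let $D_{(i)}$ be the height of the $i$-th leaf from the left. Then
$$|n^{-\gamma}h_{T_n}(u)-H(u)|\le n^{-\gamma}B_n+|n^{-\gamma}D_{(i)}-H(U_{(i)})|+|H(U_{(i)})-H(u)|.$$
Uniformly in $i$ and $u$, the first term is $\lesssim n^{-\gamma}$. The second is $\lesssim n^{-\delta}$, by (6.2) applied to each of the $n$ sample points. The Dvoretzky–Kiefer–Wolfowitz inequality gives $|U_{(i)}-u|\lesssim n^{-1/2}$ uniformly, so the third term is $\lesssim n^{-\gamma/2}$. This proves (1.2).

It remains to recover $T_\infty$ from $H$. Let $U_i<U_j$ be sample points, separated at time $\rho_{ij}$. Before that time, all of $[U_i,U_j]$ lies in one fragment. The compact sets $[U_i,U_j]\setminus O(t)$ for $t>\rho_{ij}$ are nested and non-empty, so they have a point in common. Therefore
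$$\min_{[U_i,U_j]}H=\int_0^{\rho_{ij}}|I_{U_i}(t)|^\gamma\,dt.$$
The integral is strictly increasing in its upper limit. So these minima determine the order in which the other sample points separate from any given one. Together with the order of the points in $(0,1)$, they determine $T_k$.

Thus $T_k$ is a measurable function of $(H,U_1,\dots,U_k)$. Integrating over the $U_j$ shows that every $\hat f(T_\infty)$ is a measurable function of $H$. ∎
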